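\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\hW}{\widehat W}

\title[Mixing rates from accessibility]{Polynomial mixing rates for accessible partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
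We study volume preserving partially hyperbolic $C^2$ diffeomorphisms with the accessibility property. If the center is one-dimensional, we prove that correlations of H\"older observables decay at least polynomially, whatever the center Lyapunov exponent. For a bunched center of any dimension we make the ergodicity theorem of Burns and Wilkinson effective: time averages converge at a polynomial rate, and a fixed power of the correlations is summable. As an application, every conservative partially hyperbolic $C^2$ diffeomorphism of a hyperbolic $3$-manifold mixes at least polynomially.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a diffeomorphism of a closed manifold $M$ preserving a smooth probability measure $m$. When $m$ is ergodic, we have
\begin{equation}\label{birkhoff}
\frac1n\sum_{j=0}^{n-1}\varphi(f^jx)\longrightarrow\int\varphi\,dm
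\end{equation}
almost everywhere, and when $m$ is mixing the \emph{correlations}
$$\Cor(\varphi,\psi,n)=\left|\int(\varphi\circ f^n)\,\psi\,dm-\int\varphi\,dm\int\psi\,dm\right|$$
tend to zero. For H\"older observables one would like to know the speed of both limits.

Beyond uniform hyperbolicity, the main criterion for ergodicity is \emph{accessibility}. Following the program of Pugh and Shub \cite{PS00}, Burns and Wilkinson \cite{BW10} proved that a volume preserving partially hyperbolic $C^2$ diffeomorphism is ergodic and mixing if it is accessible and center bunched; see also \cite{RRU08a}. The proof uses density points and gives no speed. Whether accessibility forces any rate of mixing has, to our knowledge, remained open, even in dimension three.

The known rates rely on additional structure. One group of results concerns isometric centers, such as those of Anosov flows and compact group extensions (e.g. \cite{D98,D02,TZ23}). Another assumes contraction or expansion on average along the center (e.g. \cite{D00,AL15,AB26}). In particular, Yang \cite{Y21} showed that an accessible conservative diffeomorphism with one-dimensional center and \emph{nonzero} center exponent is mostly expanding, up to inversion, which leads to exponential decay. These results do not cover a center that has zero exponent without being isometric, as in \cite{PT14}, nor a general center of higher dimension.

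In this paper we show that accessibility alone gives polynomial decay of correlations when the center is one-dimensional. For every accessible center bunched diffeomorphism we obtain a polynomial rate in \eqref{birkhoff} and the summability of a power of the correlations.

Our use of a tail set follows the work of Li and Vilarinho \cite{LV15} on random non-uniformly expanding maps, which builds on \cite{Y99,ALP05,G06}. They bound correlations in terms of the measure of a \emph{tail set}. Points outside it have pre-balls with bounded distortion, a coupling produces the rate, and Fubini's theorem turns averaged estimates into estimates for single realizations. Our treatment of the tail set differs in two ways. First, the tail estimate is no longer a hypothesis: we derive it from accessibility, using random partitions and a coupling that runs over spatial scales. Second, a neutral center only allows pre-balls of subexponentially small size. These are too small to build a tower, but they are large enough for an entropy estimate.

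We also borrow the fake foliations of \cite{BW10} and the way center bunching is used there. Deducing invariance along leaves from entropy goes back to \cite{LY85,AV10}, and deducing concentration from an entropy inequality to \cite{M96}. Finite time center-stable foliations on small boxes appear in \cite{DKR24}.

Our exponents are small and surely not optimal; they do not give a central limit theorem. For centers of dimension at least two, we obtain a bound at \emph{every} time only under an extra assumption (Definition \ref{d.tame}). We do not know how to remove it.

The definitions are in \S\ref{s.def} and the main results in \S\ref{s.main}. In \S\ref{s.strategy} we reduce them to three intermediate theorems, which are proved in \S\ref{s.random}, \S\ref{s.coupling} and \S\ref{s.boxes}. Applications are given in \S\ref{s.appl}.

\section{Partially hyperbolic diffeomorphisms}\label{s.def}

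Let $M$ be a closed connected manifold of dimension $d$, let $m$ be a probability measure with smooth positive density, and let $f$ be a $C^2$ diffeomorphism preserving $m$. We write $\co(L)=\|L^{-1}\|^{-1}$ for a linear isomorphism $L$.

\begin{definition}
We call $f$ \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and a Riemannian metric such that, at every point,
$$\|Df|E^s\|<\min\{1,\co(Df|E^c)\},\qquad \max\{1,\|Df|E^c\|\}<\co(Df|E^u).$$
It is \emph{center bunched} if moreover, at every point,
$$\frac{\|Df|E^c\|}{\co(Df|E^c)}<\min\left\{\|Df|E^s\|^{-1},\ \co(Df|E^u)\right\}.$$
It is \emph{accessible} if any two points are joined by a path made of finitely many \emph{legs}, each contained in a leaf of the stable foliation $W^s$ or of the unstable foliation $W^u$.
\end{definition}

Center bunching is automatic when $\dim E^c=1$. We put $E^{su}=E^s\oplus E^u$, $c=\dim E^c$ and $e=d-c$. The ball of radius $t$ about $x$ in its leaf is $W^s(x,t)$ or $W^u(x,t)$. The letter $C$ denotes large constants that may change from line to line, and $q<1$ is a constant close enough to $1$. We use four known facts.

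\begin{itemize}
\item[(P1)] The bundles of a dominated splitting, in particular $E^s,E^c,E^u$, are $\theta$-H\"older for some $0<\theta\le1$.
\item[(P2)] In small foliation boxes for $W^s$ or $W^u$, the conditional measures of $m$ have densities with respect to leaf volume whose logarithms are uniformly $\theta$-H\"older.
\item[(P3)] If $f$ is accessible, then for every $t>0$ any two points are joined by a path with a bounded number of legs, each of length at most $t$.
\item[(P4)] (Fake foliations, \cite[Proposition 3.1]{BW10}.) Let $f$ be center bunched. Given $\eps_0>0$, for small $r_1>0$ and every $p\in M$ there are foliations $\hW^s_p,\hW^c_p,\hW^{cs}_p$ of a neighborhood of $B(p,r_1)$ with these properties. Their leaves are $C^1$ and make an angle at most $\eps_0$ with $E^s$, $E^c$ and $E^s\oplus E^c$. The map $f$ sends local leaves in $B(p,r_1)$ into the corresponding leaves for $f(p)$. The first two foliations subfoliate the third, and $\hW^s_p(p)$ is a local stable manifold of $p$. Inside a leaf of $\hW^{cs}_p$, the holonomy along $\hW^s_p$ between leaves of $\hW^c_p$ is bi-Lipschitz, with a uniform constant.
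\end{itemize}

For (P1) and (P2) see \cite{BP74,PS00}. To see (P3), fix a point. The set reached from it with at most $K$ legs of length at most $t$ is compact, so by Baire's theorem it contains an open set $U$ for some $K$. Each point is joined to $U$ by a path, and nearby points are joined to $U$ by nearby paths. Compactness of $M$ concludes.

\begin{definition}\label{d.tame}
A continuous invariant splitting $TM=E^-\oplus E^+$ is \emph{tame} if it is dominated, that is $\|Df^j|E^-_x\|\le Cq^j\co(Df^j|E^+_x)$, and there are H\"older functions $\phi^\pm$ with $\int\phi^\pm dm\le0$ such that
$$\|Df^j|E^-_x\|\le C\exp S^-_j(x),\qquad \|Df^{-j}|E^+_x\|\le C\exp S_j^+(x)$$
for all $x$ and $j\ge1$. Here $S_j^-=\sum_{i=0}^{j-1}\phi^-\circ f^i$ and $S_j^+=\sum_{i=0}^{j-1}\phi^+\circ f^{-i}$.
\end{definition}

A tame splitting always exists when $\dim E^c=1$. Indeed, let $\phi=\log\|Df|E^c\|$. If $\int\phi\,dm\le0$, take $E^-=E^s\oplus E^c$, $E^+=E^u$, $\phi^-=\phi$ and $\phi^+=0$. Otherwise exchange the roles of $f$ and $f^{-1}$. In the same way, there is a tame splitting whenever $E^c$ is a dominated sum of line bundles: put in $E^-$ those with nonpositive mean exponent. When a tame splitting is given, we decrease $\theta$ so that $E^\pm$ and $\phi^\pm$ are $\theta$-H\"older.

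\section{Main results}\label{s.main}

From now on $f$ is a $C^2$ volume preserving, partially hyperbolic, center bunched and accessible diffeomorphism. For $0<\vartheta\le1$ we denote by $\|\cdot\|_\vartheta$ the $\vartheta$-H\"older norm, and we write $\|\varphi\|=\sup|\varphi|+\lip(\varphi)$.

\begin{maintheorem}\label{thA}
Assume that $\dim E^c=1$ or, more generally, that $f$ has a tame splitting. For each $0<\vartheta\le1$ there are $C,\varrho>0$ such that
$$\Cor(\varphi,\psi,n)\le C\|\varphi\|_\vartheta\|\psi\|_\vartheta\,n^{-\varrho},\qquad\forall\,n\ge1,$$
for all $\vartheta$-H\"older functions $\varphi,\psi\colon M\to\RR$.
\end{maintheorem}

The next result needs no extra assumption on the center. For a probability measure $\nu$ we write $\nu(\varphi)=\int\varphi\,d\nu$ and
$$D(\nu)=\sup_{\|\varphi\|\le1}|\nu(\varphi)-m(\varphi)|.$$
If $\nu=\rho\,m$, its relative entropy is $H(\nu)=\int\rho\log\rho\,dm$.

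\begin{maintheorem}\label{thB}
There are $C>0$ and $\tau\ge1$ such that every probability measure $\nu\ll m$ satisfies
$$\sum_{k\in\ZZ}D(f^k_*\nu)^\tau\le C\,H(\nu).$$
\end{maintheorem}

\begin{maincorollary}\label{corC}
Let $0<\vartheta\le1$ and $\tau'=\tau/\vartheta$. There is $C>0$ such that, whenever $\|\varphi\|_\vartheta\le1$:
\begin{enumerate}
\item[(i)] $\sum_{n\in\ZZ}\Cor(\varphi,\psi,n)^{\tau'}\le C$ for every measurable $\psi$ with $|\psi|\le1$;
\item[(ii)] for all $n\ge1$ and $\eps>0$,
$$m\Big\{\Big|\frac1n\sum_{j=0}^{n-1}\varphi\circ f^j-m(\varphi)\Big|>\eps\Big\}\le2\exp(-n\eps^{\tau'}/C);$$
\item[(iii)] for almost every $x$ there is a waiting time $n_0(x)$ after which the error in \eqref{birkhoff} is at most $n^{-1/(2\tau')}$, and $m\{n_0>n\}\le C\exp(-\sqrt n/C)$.
\end{enumerate}
\end{maincorollary}

\section{Overview of the strategy}\label{s.strategy}

We first prove Theorem \ref{thB}. At most times $k$, the measure $f^k_*\nu$ is almost invariant under small translations along $E^s$ and $E^u$, and accessibility forces such a measure to be close to $m$. Theorem \ref{thB} is then used twice in the proof of Theorem \ref{thA}: it bounds the tail set, and it shows that very small boxes equidistribute at most times.

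\subsection{Regular measures}
We identify a neighborhood of $p$ with a ball in $T_pM$ through $\exp_p$, and write $\nu_p$ for a measure $\nu$ read in this chart. The closed $t$-neighborhood of a set $S$ is $[S]_t$. The constants $C_0$ (large) and $R_0$ (small) below are fixed in \S\ref{s.random}.

\begin{definition}
A probability measure $\nu$ is \emph{$\delta$-regular} if
\begin{equation}\label{reg}
\nu_p(S)\le(1+C_0R^\theta)\,\nu_p\big([S+v]_{C_0R^\theta|v|+\delta}\big)+\delta
\end{equation}
for all $p\in M$, $\delta\le R\le R_0$, Borel sets $S\subset B(0,R)$ and $v\in E^{su}_p$ with $|v|\le R$.
\end{definition}

\begin{theorem}\label{t.regular}
For all small $\delta>0$ and every probability $\nu\ll m$, the measure $f^k_*\nu$ is $\delta$-regular for all but at most $C\delta^{-3}H(\nu)$ integers $k$. In particular, $m$ is $\delta$-regular.
\end{theorem}

Given $\kappa>1$, we say that $\nu$ is \emph{$r$-good} if $f^j_*\nu$ is $r^\kappa$-regular for all $|j|\le\kappa\log(1/r)$. An $r$-good measure is $t$-good for $r\le t<1$.

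\begin{theorem}\label{t.coupling}
There are $\kappa>1$ and $\alpha_0>0$ such that, for all small $r$, every $r$-good measure satisfies $D(\nu)\le r^{\alpha_0}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thB}]
Take $r=\eps^{1/\alpha_0}$ with $\eps$ small. The number of integers $k$ with $D(f^k_*\nu)>\eps$ is at most
$$(2\kappa\log(1/r)+1)\,Cr^{-3\kappa}H(\nu)\le C\eps^{-\tau_0}H(\nu),\qquad \tau_0=(3\kappa+1)/\alpha_0.$$
Since $D\le2$, summing over dyadic values of $\eps$ gives the result with $\tau=\tau_0+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Approximating $\varphi$ by Lipschitz functions gives $|\nu(\varphi)-m(\varphi)|\le CD(\nu)^\vartheta$ for every probability $\nu$. Hence
\begin{equation}\label{holder}
\sum_k|\nu(\varphi\circ f^k)-m(\varphi)|^{\tau'}\le CH(\nu).
\end{equation}
For (i), take $\nu$ proportional to $(\psi+2)m$. For (ii), let $A$ be the set where the time average exceeds $m(\varphi)+\eps$. If $m(A)>0$, take $\nu=m(\cdot\,|A)$, so that $H(\nu)=-\log m(A)$. By Jensen's inequality the left side of \eqref{holder} is at least $n\eps^{\tau'}$. The same applies to $-\varphi$. For (iii), take $\eps=n^{-1/(2\tau')}$ in (ii) and sum over $n$.
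\end{proof}

\subsection{Tail sets and small boxes}
Assume now that $E^-\oplus E^+$ is tame. Put $\upsilon=1-\theta/(2\tau)$ and define the \emph{tail set}
$$\Gamma_n=\big\{x\in M:\ S_j^-(x)>n^\upsilon\text{ or }S_j^+(x)>n^\upsilon\text{ for some }1\le j\le n\big\}.$$
For $j\le n$ we have $j(n^\upsilon/j)^{\tau/\theta}\ge\sqrt n$. So Corollary \ref{corC}(ii), applied to $f$ and $f^{-1}$, gives
\begin{equation}\label{tail}
m(\Gamma_n)\le4n\exp(-\sqrt n/C).
\end{equation}
Let $b=\exp(-3n^\upsilon)$. In the chart at $p$ consider the box
$$Q_p=\{z^-+z^+:\ z^\pm\in E^\pm_p,\ |z^\pm|\le b\},$$
and let $\mu_p$ be its normalized Lebesgue measure, regarded as a measure on $M$. Then $H(\mu_p)\le Cn^\upsilon$. Up to sign, $\exp_p^{-1}z$ is the parallel transport of $\exp_z^{-1}p$. Thus, by (P1), the set $\{p:z\in Q_p\}$ lies between the dilates $(1\pm Cb^\theta)Q_z$. It follows that
\begin{equation}\label{average}
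\int\mu_p\,dm(p)\ \text{ has density }1+O(b^\theta)\text{ with respect to }m.
\end{equation}
On a typical box, the past and the future are almost independent.

\begin{theorem}\label{t.boxes}
Let $n$ be large, $n/3\le k\le2n/3$ and $\|\varphi\|,\|\psi\|\le1$. Then $\Phi=\varphi\circ f^k$ and $\Psi=\psi\circ f^{k-n}$ satisfy
$$\int\big|\mu_p(\Phi\Psi)-\mu_p(\Phi)\mu_p(\Psi)\big|\,dm(p)\le C\big(m(\Gamma_n)+b^{\theta/4}\big).$$
\end{theorem}

\subsection{From boxes to correlations}
\begin{proof}[Proof of Theorem \ref{thA}]
Let $\|\varphi\|,\|\psi\|\le1$ and $m(\varphi)=0$. For every $k$ as above, $\Cor(\varphi,\psi,n)=|m(\Phi\Psi)|$. By \eqref{average} and Theorem \ref{t.boxes},
$$\Cor(\varphi,\psi,n)\le\int D(f^k_*\mu_p)\,dm(p)+C\big(m(\Gamma_n)+b^{\theta/4}\big).$$
The left side does not depend on $k$, so we may average over $n/3\le k\le2n/3$. By Theorem \ref{thB} and Jensen's inequality, the average of $D(f^k_*\mu_p)$ is at most $C(H(\mu_p)/n)^{1/\tau}$. Together with \eqref{tail}, this gives
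$$\Cor(\varphi,\psi,n)\le Cn^{-(1-\upsilon)/\tau}.$$
The H\"older case follows, with a smaller exponent, by mollifying $\varphi$ and $\psi$ at a scale equal to a small power of $1/n$.
\end{proof}

\section{Applications}\label{s.appl}

We say that a volume preserving diffeomorphism \emph{mixes polynomially} if it satisfies the conclusion of Theorem \ref{thA}. In the first two applications accessibility is not assumed.

\subsection{Three-dimensional manifolds}

\begin{theorem}
A volume preserving partially hyperbolic $C^2$ diffeomorphism of a closed $3$-manifold $M$ mixes polynomially in each of the following cases:
\begin{enumerate}
\item[(i)] $M$ is hyperbolic;
\item[(ii)] $M$ is a nilmanifold other than $\mathbb T^3$;
\item[(iii)] $M=\mathbb T^3$ and the diffeomorphism is homotopic to an Anosov automorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
The diffeomorphism is accessible in case (i) by \cite{FP22}, and in case (ii) by \cite{RRU08b}. In case (iii) it is accessible or Anosov, by \cite{HU14,GS20}. In the Anosov case correlations decay exponentially, and otherwise Theorem \ref{thA} applies.
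\end{proof}

Case (iii) includes the examples with zero center exponent of \cite{PT14}.

\subsection{Typical diffeomorphisms with one-dimensional center}
Among volume preserving partially hyperbolic $C^r$ diffeomorphisms with one-dimensional center, $2\le r\le\infty$, accessibility holds on a $C^1$-open and $C^r$-dense set \cite{RRU08a}. Theorem \ref{thA} therefore gives the following.

\begin{theorem}
In this class, polynomial mixing holds on a $C^1$-open and $C^r$-dense set.
\end{theorem}

\subsection{Center exponents of one sign}
Corollary \ref{corC} also supplies the tail estimate that inducing schemes require.

\begin{theorem}
Let $f$ be as in \S\ref{s.main}. If the center Lyapunov exponents of $m$ are all positive, or all negative, then correlations of H\"older observables decay exponentially.
\end{theorem}

\begin{proof}
Replacing $f$ by a positive or negative iterate, we may assume that the H\"older function $\phi=\log\|Df^{-1}|E^c\oplus E^u\|$ has negative mean. Let $\mathcal E(x)$ be the time after which all time averages of $\phi$ stay below $m(\phi)/2$. By Corollary \ref{corC}(ii), $\exp(\mathcal E/C)$ is integrable for some $C$. The conditional measures of $m$ on Pesin unstable manifolds have positive continuous densities \cite{LY85}. So, by Fubini's theorem, $\mathcal E$ has an exponential tail for the Lebesgue measure of some local unstable disc. By \cite{AL15}, for a transitive $f$ this implies that some iterate has a physical measure with exponential decay of correlations. All iterates of $f$ are ergodic, so this measure is $m$, and the decay passes from the iterate to $f$.
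\end{proof}

\section{Random partitions}\label{s.random}

Here we prove Theorem \ref{t.regular}. We establish \eqref{reg} for $v\in E^u_p$, with $C\delta$ in place of $\delta$. The case $v\in E^s_p$ follows by considering $f^{-1}$. Applying the two inequalities in succession, with $R$ replaced by a fixed multiple, and renaming $\delta$, we get \eqref{reg} for suitable $C_0$ and $R_0$.

\subsection{Sliding along unstable leaves}
By (P1), in the chart at $p$ the unstable plaques in $B(0,CR)$ are graphs over $E^u_p$ with slope $O(R^\theta)$. For $v\in E^u_p$ with $|v|\le R$, let $T_vz$ be the point of the plaque of $z$ whose $E^u_p$-coordinate is that of $z$ plus $v$. The map $T_v$ is injective and
\begin{equation}\label{slide1}
|T_vz-z-v|\le CR^\theta|v|.
\end{equation}
By (P2), the conditional densities of $m$ in the $E^u_p$-coordinate vary by a factor $1+O(R^\theta)$ on each plaque. Hence, if $g\ge0$ and $g\circ T_v=g$ on a Borel set $S\subset B(0,CR)$, then
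\begin{equation}\label{slide2}
\int_Sg\,dm\le(1+CR^\theta)\int_{T_vS}g\,dm.
\end{equation}

\subsection{The partitions}
Embed $M$ smoothly in a Euclidean space by a $1$-Lipschitz map. Take the cubical grid of side $\delta$, translated by a vector $\omega$ chosen uniformly in one cube. It cuts $M$ into \emph{cells} of diameter at most $C\delta$. Let $\xi$ be the measurable partition obtained by dividing each cell along the unstable plaques of a foliation box of small fixed size about it. Put
$$\xi_k=\bigvee_{j\le k}f^{-j}\xi .$$
For an integer $L$ and $t\in\{1,2\}$, let $Z(t)$ be the set of points $z$ such that, for some $j\ge L$, the point $f^{-j}z$ is within distance $tq^j$ of a wall of the grid. For each $z$, the probability that $z\in Z(2)$ is at most $Cq^L/\delta$. We choose $L\le C\log(1/\delta)$ so that this is at most $\delta$. Since $f^{-1}$ contracts unstable leaves by the factor $q$, we have:
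\begin{itemize}
\item[(a)] if $z\notin Z(1)$, then $W^u(z,1)$ lies in one atom of $f^k\xi_{k-L}$;
\item[(b)] an atom of $f^k\xi_k$ that meets $Z(1)$ is contained in $Z(2)$.
\end{itemize}

Let $\nu=\rho\,m$ with $H(\nu)<\infty$, and let $\rho_k$ be the conditional expectation of $\rho$ given $\xi_k$, with respect to $m$. The numbers $H_k=\int\rho_k\log\rho_k\,dm$ increase with $k$ and lie in $[0,H(\nu)]$. Pinsker's inequality gives $\|\rho_k-\rho_{k-L}\|_{L^1}^2\le2(H_k-H_{k-L})$. So, for every $\omega$,
\begin{equation}\label{pinsker}
\sum_{k\in\ZZ}\|\rho_k-\rho_{k-L}\|_{L^1}^2\le2LH(\nu).
\end{equation}

\begin{lemma}\label{l.time}
Write $\nu^k=f^k_*\nu$. Suppose that for some $\omega$ we have
$$\nu^k(Z(2))\le2\delta\quad\text{and}\quad\|\rho_k-\rho_{k-L}\|_{L^1}\le\delta.$$
Then $\nu^k$ satisfies \eqref{reg} for $v\in E^u_p$, with $C\delta$ in place of $\delta$.
\end{lemma}

\begin{proof}
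Let $\nu'=f^k_*(\rho_km)$ and $\nu''=f^k_*(\rho_{k-L}m)$. These measures differ by at most $\delta$ on every set. The measures $\nu^k$ and $\nu'$ agree on unions of atoms of $f^k\xi_k$. In particular they agree on cells, so $\nu^k(S)\le\nu'([S]_{C\delta})$ and $\nu'(S)\le\nu^k([S]_{C\delta})$ for all $S$. By (b),
$$\nu''(Z(1))\le\nu'(Z(1))+\delta\le\nu^k(Z(2))+\delta\le3\delta.$$
By (a), the density of $\nu''$ is unchanged by $T_v$ at points outside $Z(1)$. Using \eqref{slide2} and then \eqref{slide1}, we obtain
\begin{align*}
\nu^k(S)&\le\nu''\big([S]_{C\delta}\setminus Z(1)\big)+4\delta\le(1+CR^\theta)\,\nu''\big(T_v[S]_{C\delta}\big)+4\delta\\
&\le(1+CR^\theta)\,\nu^k\big([S+v]_{CR^\theta|v|+C\delta}\big)+C\delta.\qedhere
\end{align*}
\end{proof}

\subsection{Counting the exceptional times}
Let $I$ be a finite set of times at which the conclusion of Lemma \ref{l.time} fails. By Fubini's theorem, $\nu^k(Z(2))$ has mean at most $\delta$ over $\omega$. So for each $k$ the first hypothesis of the lemma holds with probability at least $1/2$. By Fubini's theorem again, there is one $\omega$ for which it holds for at least half of the $k\in I$. For these $k$ the second hypothesis fails, and \eqref{pinsker} gives $\#I\le4L\delta^{-2}H(\nu)$. This proves Theorem \ref{t.regular}.

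\section{Transport and coupling}\label{s.coupling}

In this section we prove Theorem \ref{t.coupling}. We show that a local average of a good measure at one point almost equals a local average, at a comparable scale, at any other point. Two averages at the same point can then be coupled.

\subsection{Slices}
Write the vectors of $T_pM$ as $(a,v)\in E^c_p\times E^{su}_p$. Let $B_\ell$ be the ball of radius $\ell$ about $0$ in $E^{su}_p$, and $|V|$ the volume of $V\subset E^{su}_p$. For a $1$-Lipschitz map $G\colon E^c_p\to E^{su}_p$ and $A\subset E^c_p$, put
$$\langle A,G,V\rangle=\{(a,G(a)+v):a\in A,\ v\in V\},\qquad \nu[p,G,V](A)=\frac{\nu_p\langle A,G,V\rangle}{|V|}.$$
The measure $\nu[p,G,V]$ is a \emph{slice} of $\nu$ along the graph of $G$. It depends very little on $V$.

\begin{lemma}\label{l.thick}
Given $K\ge1$ there is $C$ with the following property. Let $R$ be small, $\eta=R^{\theta/2}$, $\ell\le R$ and $\delta\le\eta^2\ell$. Suppose that the graph of $G$ over $A$ lies in $B(0,R)$, and that $V,V'$ are convex sets between $B_{\ell/K}$ and $B_{K\ell}$. If $\nu$ is $\delta$-regular, then
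$$\nu[p,G,V](A)\le(1+C\eta)\,\nu[p,G,V']\big([A]_{C\eta^2\ell}\big)+C\delta(\eta\ell)^{-e}.$$
\end{lemma}

\begin{proof}
Let $s=\eta\ell$ and $V''=(1-2K\eta)V'$. For $u\in[V]_s$ and $w\in V''$, apply \eqref{reg} with radius $CR$ and the vector $w-u$. As $G$ is Lipschitz, we get
$$\nu_p\langle A,G,u+B_s\rangle\le(1+C\eta^2)\,\nu_p\langle[A]_t,G,w+B_{s+t}\rangle+\delta,\qquad t=C\eta^2\ell.$$
For small $R$ we have $t\le s$, so $w+B_{s+t}\subset V'$ by convexity. Averaging over $u$ and $w$ gives
$$\frac{|B_s|}{|[V]_s|}\,\nu_p\langle A,G,V\rangle\le(1+C\eta^2)\frac{|B_{s+t}|}{|V''|}\,\nu_p\langle[A]_t,G,V'\rangle+\delta.$$
The ratios $|[V]_s|/|V|$, $|V'|/|V''|$ and $|B_{s+t}|/|B_s|$ are all $1+O(\eta)$.
\end{proof}

\subsection{Transport along one leg}
For small $r>0$ we put
$$\ell_*=r^{1-\theta/4},\qquad \sigma_p=\nu[p,0,B_{\ell_*}].$$
Note that $r/\ell_*=r^{\theta/4}$ and $\ell_*^{1+\theta}\le r^{1+\theta/2}$. Let $\BB_p(t)$ be the open ball of radius $t$ about $0$ in $E^c_p$. We call two measures $\sigma,\sigma'$ on $\BB_x(2r)$ \emph{$\eps$-close} if
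$$\sigma(A)\le(1+\eps)\,\sigma'([A]_{\eps r})+\eps r^c\qquad\text{whenever }[A]_{\eps r}\subset\BB_x(2r),$$
and the same holds with $\sigma$ and $\sigma'$ exchanged. If consecutive terms in a chain of $N\le1/\eps$ measures are $\eps$-close, then the two ends are $3N\eps$-close. For an embedding $h$ we write $h^*\sigma(A)=\sigma(hA)$.

\begin{lemma}\label{l.leg}
There are $r_2>0$, $0<\alpha\le\theta/4$ and $\kappa\ge d+2$ with the following property. Let $y\in W^s(x,r_2)\cup W^u(x,r_2)$ and let $r$ be small. Then there are a number $J\in[1/C,C]$ and a $C$-bi-Lipschitz embedding $h\colon\BB_x(3r)\to E^c_y$, with $h(0)=0$, such that $\sigma_x$ and $J\,h^*\sigma_y$ are $r^\alpha$-close for every $r$-good $\nu$.
\end{lemma}

\begin{proof}
By symmetry we assume that $y\in W^s(x,r_2)$. Write $x_j=f^jx$ and $y_j=f^jy$.

\smallskip
\emph{The stopping time.} By partial hyperbolicity and center bunching, there are positive continuous functions $\lambda,\gamma^-,\gamma^+$ with
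$$\|Df|E^s\|<\lambda,\qquad\gamma^-<\co(Df|E^c)\le\|Df|E^c\|<\gamma^+,$$
$$\lambda\le q,\qquad\lambda\le q\gamma^-,\qquad\lambda\gamma^+\le q\gamma^-.$$
Let $\lambda_j,\gamma_j^\pm$ be their products over $x_0,\dots,x_{j-1}$. Fix $\Lambda>1$ with $\gamma^+\le\Lambda$, and $0<\beta\le1/2$ with $4\beta\log\Lambda\le\log(1/q)$. Let $k$ be the first integer such that
\begin{equation}\label{stop}
\lambda_k\le r^{1+\beta}\gamma_k^-.
\end{equation}
Then $k\le C\log(1/r)$. We claim that
\begin{equation}\label{small}
r\gamma_j^+\le Cr^\beta,\qquad0\le j\le k.
\end{equation}
This is clear if $\Lambda^j\le r^{-1/2}$. Otherwise $q^j\le r^{2\beta}$. The minimality of $k$ gives $r^{1+\beta}\le C\lambda_j/\gamma^-_j$, and so
$r\gamma_j^+\le Cr^{-\beta}\lambda_j\gamma_j^+/\gamma_j^-\le Cr^{-\beta}q^j\le Cr^\beta$.

\smallskip
\emph{Two center discs.} Take $\eps_0$ and $r_1$ in (P4) so small that, on $B(p,r_1)$, the numbers $\lambda(p)$ and $\gamma^\pm(p)$ also bound the derivative of $f$ along $\hW^s_p$ and $\hW^c_p$. We also require that local leaves of $\hW^c$ be graphs of $1$-Lipschitz maps in the charts at nearby points. Take $r_2$ much smaller than $r_1$.

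Let $\iota\colon\BB_x(3r)\to\hW^c_x(x)$ be the graph parametrization. Let $\iota'$ be $\iota$ followed by the fake stable holonomy to $\hW^c_x(y)$; it is uniformly bi-Lipschitz and $\iota'(0)=y$. By induction on $j\le k$, using \eqref{small}, the points $f^j\iota(a)$ and $f^j\iota'(a)$ stay in $\hW^c_{x_j}(x_j)$ and $\hW^c_{x_j}(y_j)$, within distance $Cr^\beta$ of $x_j$ and $y_j$. They are joined by a fake stable arc in $B(x_j,r_1)$, and
\begin{equation}\label{near}
\dist(f^j\iota(a),f^j\iota'(a))\le Cr_2\lambda_j.
\end{equation}

We read the first disc in the chart at $p_j=x_j$. We read the second in the chart at $p_j'=y_j$ for $j<k$, and at $p'_k=x_k$ for $j=k$. In these charts
$$f^j\iota(a)=(g_ja,\,G_j(g_ja)),\qquad f^j\iota'(a)=(g'_ja,\,G'_j(g'_ja)),$$
where $G_j,G_j'$ are $1$-Lipschitz. By \eqref{stop}, \eqref{small} and \eqref{near}, all these points lie in $B(0,R_1)$, where $R_1=Cr^\beta$. We have $g_0=\mathrm{id}$, and we set $h=g_0'$. The maps $g_j$ and $g'_j$ are open embeddings that locally multiply distances by at least $\gamma_j^-/C$. Lifting segments, we get
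\begin{equation}\label{lift}
[g_jA]_t\subset g_j\big([A]_{Ct/\gamma_j^-}\big)\qquad\text{if }[A]_{Ct/\gamma_j^-}\subset\BB_x(3r),
\end{equation}
and likewise for $g_j'$.

Let $f_j$ be $f$ read in the charts at $p_j$ and $p_{j+1}$. On $B(0,CR_1)$ its derivative is within $CR_1^\theta$ of $L_j=Df(x_j)$, which respects the splitting $E^c\oplus E^{su}$. The same holds for the primed charts with $L_j'=Df(y_j)$. For $j=k-1$ we compose this map with one from $T_{y_k}M$ to $T_{x_k}M$ that respects the splitting and is $CR_1^\theta$-close to parallel transport. Put
$$J_j=\prod_{i<j}\big|\det L_i|E^{su}\big|,\qquad J_j'=\prod_{i<j}\big|\det L'_i|E^{su}\big|,\qquad J=J_k/J_k'.$$
By (P1) and $\dist(x_j,y_j)\le q^j$, we have $1/C\le J\le C$.

\smallskip
\emph{A chain of slices.} On $\BB_x(2r)$ consider the measures
$$\Sigma_j(\ell)=J_j\,g_j^*\big((f^j_*\nu)[p_j,G_j,B_\ell]\big),\qquad
\Sigma'_j(\ell)=JJ'_j\,(g'_j)^*\big((f^j_*\nu)[p'_j,G'_j,B_\ell]\big).$$
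Let $\ell_0=r\min_{0\le j\le k}\gamma_j^-$ and $\ell_1=r\gamma_k^-$. Then $\ell_0\le r$ and $r^C\le\ell_0\le\ell_1\le R_1$. Also $J_j,J_j'\le r^{-C}$. Hence we can fix $\kappa$ so that $k\le\kappa\log(1/r)$ and so that, in each use of Lemma \ref{l.thick} below, $\delta=r^\kappa$ is admissible and contributes an additive error at most $r^{c+1}$. We check that the following pairs are $\eps$-close, where $\eps$ is a fixed positive power of $r$.

(1) \emph{The measures $\sigma_x$ and $\Sigma_0(\ell_*)$.} Since $|G_0|\le Cr$ on the relevant set, we have $\langle A,0,B_{\ell_*}\rangle\subset\langle A,G_0,B_{\ell_*+Cr}\rangle$, and the same with $0$ and $G_0$ exchanged. The two balls have volume ratio $1+O(r^{\theta/4})$. Lemma \ref{l.thick} with $R=\ell_*$ restores the radius $\ell_*$, and enlarges $A$ by at most $Cr^{1+\theta/2}$.

(2) \emph{The measures $\Sigma_0(\ell)$ and $\Sigma_0(\ell')$, for $\ell,\ell'\in[\ell_0,\ell_*]$ within a factor $2$.} This is Lemma \ref{l.thick} with $R=\ell_*$.

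(3) \emph{The measures $\Sigma_j(\ell_0)$ and $\Sigma_{j+1}(\ell_0)$, for $j<k$.} For $v\in B_{\ell_0}$ we have
$$f_j\big(g_ja,\,G_j(g_ja)+v\big)=\big(g_{j+1}a,\,G_{j+1}(g_{j+1}a)+L_jv\big)+O(R_1^\theta\ell_0).$$
Therefore
$$f_j\langle g_jA,G_j,B_{\ell_0}\rangle\subset\big\langle[g_{j+1}A]_{CR_1^\theta\ell_0},\,G_{j+1},\,V\big\rangle,\qquad V=(1+CR_1^\theta)L_jB_{\ell_0}.$$
Here $|V|/|B_{\ell_0}|=(1+O(R_1^\theta))J_{j+1}/J_j$. Lemma \ref{l.thick}, applied to $f^{j+1}_*\nu$ with $R=2R_1$, replaces $V$ by $B_{\ell_0}$. By \eqref{lift}, the set $A$ is enlarged by at most $CR_1^\theta r$. The opposite inequality follows in the same way from $f_j^{-1}$.

(4) \emph{The measures $\Sigma_k(\ell)$ and $\Sigma_k(\ell')$, for $\ell,\ell'\in[\ell_0,\ell_1]$ within a factor $2$.} Use Lemma \ref{l.thick} with $R=R_1$. By \eqref{lift}, the enlargement is at most $CR_1^\theta\ell_1/\gamma_k^-=CR_1^\theta r$.

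(5) \emph{The measures $\Sigma_k(\ell_1)$ and $\Sigma'_k(\ell_1)$.} They use the same chart and the same factor $J_k$. By \eqref{stop} and \eqref{near}, with $t=Cr^\beta\ell_1$ we have
$$\langle g_kA,G_k,B_{\ell_1}\rangle\subset\langle[g_k'A]_t,G_k',B_{\ell_1+t}\rangle,$$
and symmetrically. Lemma \ref{l.thick} with $R=2R_1$ restores the radius $\ell_1$. By \eqref{lift}, the enlargement is at most $C(r^\beta+R_1^\theta)r$.

Steps (1)--(4) hold equally for the primed measures, with $Jh^*\sigma_y$ in place of $\sigma_x$. We have thus joined $\sigma_x$ to $Jh^*\sigma_y$ by a chain of $O(\log(1/r))$ measures whose consecutive terms are $\eps$-close. The lemma follows.
\end{proof}

\subsection{Transport of local averages}
We first need an upper bound on the mass of balls.

\begin{lemma}\label{l.balls}
If $r$ is small and $\nu$ is $r$-good, then $\nu(B(x,r))\le Cr^d$ for all $x\in M$.
\end{lemma}

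\begin{proof}
Let $t$ be a fixed multiple of $r$ and let $w,w'\in B_{\ell_*}$. Since $\ell_*^{1+\theta}+r^\kappa=o(r)$, regularity gives
$$\nu_p(B(w,t))\le2\nu_p(B(w',2t))+r^\kappa.$$
Taking $w=0$ and averaging over $w'\in B_{\ell_*/2}$, we get
$$\nu(B(p,r/C))\le Cr^e\sigma_p(\BB_p(r))+r^d.$$
Taking $w'=0$ and covering $\BB_p(Kr)\times B_{\ell_*}$ by $O((\ell_*/r)^e)$ balls $B(w,t)$, we get
$$r^e\sigma_p(\BB_p(Kr))\le C\nu(B(p,Cr))+Cr^d$$
for each fixed $K$. So, for $x,y$ as in Lemma \ref{l.leg},
$$\nu(B(x,r/C))\le C\nu(B(y,Cr))+Cr^d.$$
By (P3), applying this a bounded number of times with increasing radii extends it to all pairs $x,y$, with a larger $C$. Integrating in $y$ with respect to $m$ gives $\nu(B(x,r/C))\le Cr^d$. A ball of radius $r$ is covered by a bounded number of these balls.
\end{proof}

A \emph{$(K,r)$-bump at $x$} is a function $\Phi\ge0$ on $M$, supported in $B(x,Kr)$, such that
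$$m(\Phi)=1,\qquad\lip(\Phi)\le Kr^{-d-1},\qquad\Phi(x)\ge r^{-d}/K.$$

\begin{lemma}\label{l.bumps}
Given $K$ there is $K'$ with the following property. For small $r$, any $x,y\in M$ and any $(K,r)$-bump $\Phi$ at $x$, there is a $(K',r)$-bump $\Psi$ at $y$ such that $|\nu(\Phi)-\nu(\Psi)|\le K'r^\alpha$ for every $r$-good $\nu$.
\end{lemma}

\begin{proof}
In this proof the constants depend on $K$. By (P3) it suffices to treat $x,y$ as in Lemma \ref{l.leg}. Put $\bar\Phi(a)=\int\Phi(a,v)\,dv$. Replacing $r$ by a fixed multiple, we may assume that $\bar\Phi$ is supported in $\BB_x(r)$. We have $\lip(\bar\Phi)\le Cr^{-c-1}$ and $\bar\Phi(0)\ge r^{-c}/C$. We claim that
\begin{equation}\label{convert}
|\nu(\Phi)-\sigma_x(\bar\Phi)|\le Cr^{\theta/4}.
\end{equation}
Let $w\in B_{\ell_*}$. Apply \eqref{reg} with $R=2\ell_*$ to the superlevel sets of $\Phi$ and of $\Phi(\cdot-w)$, and integrate over the levels. With Lemma \ref{l.balls} this gives
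$$|\nu_x(\Phi)-\nu_x(\Phi(\cdot-w))|\le C\big(\ell_*^\theta+\ell_*^{1+\theta}/r+r^{\kappa-d}\big)\le Cr^{\theta/2}.$$
The average of $\Phi(a,v-w)$ over $w\in B_{\ell_*}$ equals $\bar\Phi(a)1_{B_{\ell_*}}(v)/|B_{\ell_*}|$, except on the set where $|a|\le r$ and $\big||v|-\ell_*\big|\le Cr$. By Lemma \ref{l.balls} this set has measure at most $Cr^{c+1}\ell_*^{e-1}$. Both functions are at most $Cr^{-c}\ell_*^{-e}$, so their integrals differ by at most $Cr/\ell_*$. This proves \eqref{convert}.

Let $\chi$ be the multiple of $(r-|v|)_+$ with integral one on $E^{su}_y$. In the chart at $y$ define
$$\Psi_0(a,v)=J\,\bar\Phi(h^{-1}a)\,\chi(v),$$
extended by zero. It is supported in $B(y,Cr)$, and satisfies $\lip(\Psi_0)\le Cr^{-d-1}$ and $\Psi_0(y)\ge r^{-d}/C$. The proof of \eqref{convert} applies to it and gives
$$|\nu(\Psi_0)-J(h^*\sigma_y)(\bar\Phi)|\le Cr^{\theta/4}.$$
The measures $\sigma_x$ and $Jh^*\sigma_y$ are $r^\alpha$-close, and by Lemma \ref{l.balls} they give mass $O(r^c)$ to $\BB_x(2r)$. Integrating over the superlevel sets of $\bar\Phi$, we see that their integrals of $\bar\Phi$ differ by $O(r^\alpha)$. Hence $|\nu(\Phi)-\nu(\Psi_0)|\le Cr^\alpha$.

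The function $\Psi_0$ does not depend on $\nu$, and $m$ is $r$-good. So $m(\Psi_0)=1+O(r^\alpha)$. Since $\nu(\Psi_0)\le C$, the function $\Psi=\Psi_0/m(\Psi_0)$ has the required properties.
\end{proof}

\subsection{Coupling across scales}
Let $\nu$ be $r$-good. For small $t\ge r$, let $\Theta_{x,t}$ be the multiple of $(t-\dist(x,\cdot))_+$ with $m$-integral one. It is a $(K,t)$-bump at $x$ for a uniform $K$. Let $K'\ge K$ be given by Lemma \ref{l.bumps}. A $(K',t)$-bump at $y$ is at least $t^{-d}/(2K')$ on $B(y,t/(2K'^2))$. Hence there is $0<\zeta<1$ such that
\begin{equation}\label{overlap}
m(\min\{\Phi,\Psi\})\ge\zeta\qquad\text{for any two $(K',t)$-bumps at the same point.}
\end{equation}
We define $F_t(x)=\nu(\Theta_{x,t})$, $\osc(t)=\sup F_t-\inf F_t$ and
$$N(t)=\sup|\nu(\Phi)-m(\Phi)|,$$
where the supremum is over all $\Phi$ supported in a ball of radius $t$ with $\lip(\Phi)\le t^{-d-1}$. By Lemma \ref{l.balls}, both $\osc(r)$ and $N(r)$ are at most $C$.

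For a Lipschitz function $\Phi$, let $\Phi^t=\int\Phi(x)\Theta_{x,t}\,dm(x)$. Then $\nu(\Phi^t)=m(\Phi F_t)$ and $m(\Phi^t)=m(\Phi)$, and we have the usual mollifier bounds
\begin{equation}\label{mollify}
\sup|\Phi-\Phi^t|\le Ct\|\Phi\|,\qquad\|\Phi^t\|\le C\|\Phi\|.
\end{equation}
Taking $\Phi=1$ gives $m(F_t)=1+O(t)$, so that
\begin{equation}\label{Ft}
\sup|F_t-1|\le\osc(t)+Ct.
\end{equation}

Let $L\ge2$ with $Lt$ small; the constants in the next three displays do not depend on $L$. Suppose that $\Phi$ is supported in a ball of radius $K'Lt$ and $\lip(\Phi)\le K'(Lt)^{-d-1}$. By \eqref{mollify}, a partition of unity at scale $t$ splits $\Phi-\Phi^t$ into at most $CL^d$ functions, each supported in a ball of radius $t$ and with Lipschitz constant at most $C(Lt)^{-d-1}$. Therefore
\begin{equation}\label{finer}
|\nu(\Phi)-m(\Phi F_t)|=|(\nu-m)(\Phi-\Phi^t)|\le CN(t)/L.
\end{equation}
With \eqref{Ft}, this gives a constant $C_1$ such that
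\begin{equation}\label{recN}
N(Lt)\le C_1\big(\osc(t)+t+N(t)/L\big).
\end{equation}

Now let $x,y\in M$, and let $\Psi$ be the bump at $y$ that Lemma \ref{l.bumps} assigns to $\Theta_{x,Lt}$. By \eqref{overlap}, the densities $\Psi$ and $\Theta_{y,Lt}$ share a mass at least $\zeta$. So their integrals against $F_t$ differ by at most $(1-\zeta)\osc(t)$. Applying \eqref{finer} to both, we obtain
\begin{equation}\label{recosc}
\osc(Lt)\le(1-\zeta)\osc(t)+CN(t)/L+K'(Lt)^\alpha.
\end{equation}
Put $X(t)=\osc(t)+\zeta N(t)/(2C_1)$. For a large fixed $L$, \eqref{recN} and \eqref{recosc} give
$$X(Lt)\le(1-\zeta/2)X(t)+Ct^\alpha.$$
We iterate this from $t=r$ until $t\in[r^{1/2},Lr^{1/2})$, which takes at least $\log(1/r)/(2\log L)$ steps. At that scale $X(t)\le Cr^{\alpha_1}$ for some $\alpha_1>0$. Finally, for $\|\varphi\|\le1$, \eqref{mollify} and \eqref{Ft} give
$$|\nu(\varphi)-m(\varphi)|\le\sup|\varphi-\varphi^t|+\sup|F_t-1|\le C(r^{1/2}+r^{\alpha_1}).$$
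This proves Theorem \ref{t.coupling}.

\section{Independence outside the tail set}\label{s.boxes}

It remains to prove Theorem \ref{t.boxes}. We construct two foliations along which $\Phi$ and $\Psi$ are almost constant, and show that they define almost volume preserving product coordinates on most of a typical box.

\subsection{Finite time foliations}
Cover $M$ by finitely many small balls $U_i$. Near the closure of each, choose a smooth map $u_i$ to $\RR^{\dim E^+}$ whose derivative is injective on $E^+$. Let $Y=\bigcup_i\partial U_i$. At a point of $M\setminus Y$ put $u=u_i$, where $U_i$ is the first ball containing it. Let $\mathcal G^-$ be the foliation of $M\setminus f^{-k}Y$ by the connected components of the level sets of $u\circ f^k$.

Let $w=w^-+w^+$ be tangent to $\mathcal G^-$ at $z$. Then $|Df^kw^+|\le C|Df^kw^-|$, so domination gives $|Df^jw^+|\le Cq^{k-j}|Df^jw^-|$ for $0\le j\le k$. Thus the leaves make an angle $O(q^k)$ with $E^-$, which is $O(b^\theta)$ because $k\ge n/3$. Moreover,
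\begin{equation}\label{growth}
|Df^jw|\le C\exp(S_j^-(z))\,|w|,\qquad0\le j\le k.
\end{equation}
Exchanging $E^-$ and $E^+$ and using $f^{k-n}$, we define in the same way a set $Y'$ and a foliation $\mathcal G^+$ almost tangent to $E^+$. Let
$$\Omega=\big\{z\notin\Gamma_n:\ \dist(f^kz,Y)>b^{1/2},\ \dist(f^{k-n}z,Y')>b^{1/2}\big\}.$$
By the invariance of $m$,
\begin{equation}\label{omega}
m(M\setminus\Omega)\le m(\Gamma_n)+Cb^{1/2}.
\end{equation}

\subsection{Pre-balls and distortion}
Put $\mathcal J(z)=\big|\det D(u\circ f^k)|E^+_z\big|$.

\begin{lemma}\label{l.preball}
Let $n$ be large and $z\in\Omega\cap Q_p$. The leaf of $\mathcal G^-$ through $z$ contains a graph $\Delta^-(z)\ni z$ over the ball of radius $2b$ in $E^-_p$, with slope $O(b^\theta)$. For $z'\in\Delta^-(z)$ and $0\le j\le k$,
$$\dist(f^jz,f^jz')\le b^{1/2},\qquad\Big|\log\frac{\mathcal J(z)}{\mathcal J(z')}\Big|\le b^{\theta/4}.$$
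\end{lemma}

\begin{proof}
Consider a path in the leaf that starts at $z$ and has length $O(b)$. As long as its first $k$ images have length at most $b^{1/2}$, its points $z'$ satisfy
$$S_j^-(z')\le S_j^-(z)+Cnb^{\theta/2}\le n^\upsilon+1.$$
By \eqref{growth}, those images then have length at most $C\exp(n^\upsilon)b=Cb^{2/3}$, which is less than $b^{1/2}/2$. By continuity this bound holds along the whole path. In particular its image under $f^k$ stays at distance at least $b^{1/2}/2$ from $Y$, so the leaf does not end within distance $O(b)$ of $z$. Its tangent spaces there make an angle $O(b^\theta)$ with $E^-_p$, which gives the graph.

By the invariance of $E^+$,
$$\mathcal J(z)=\big|\det Du|E^+_{f^kz}\big|\prod_{j<k}\big|\det Df|E^+_{f^jz}\big|.$$
By (P1), its logarithm varies by at most $Cnb^{\theta/2}\le b^{\theta/4}$ on the graph.
\end{proof}

The symmetric statement gives a graph $\Delta^+(z)$ in the leaf of $\mathcal G^+$.

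\subsection{Product coordinates}
We work in the chart at $p$. For $z\in\Omega\cap Q_p$, let $\pi^+z$ be the point of $\Delta^-(z)\cap E^+_p$, and $\pi^-z$ the point of $\Delta^+(z)\cap E^-_p$. Put $\Pi z=\pi^-z+\pi^+z$. Then $|\Pi z-z|\le Cb^{1+\theta}$.

The map $\Pi$ is injective. Indeed, two graphs in leaves of the same foliation coincide if they meet, while a graph $\Delta^-$ meets a graph $\Delta^+$ at most once.

Being holonomy maps, $\pi^\pm$ extend to $C^1$ maps near each $z\in\Omega\cap Q_p$, and
\begin{equation}\label{level}
u\circ f^k\circ\pi^+=u\circ f^k.
\end{equation}
At a point of $\Delta^-(z)$, the kernel of $D(u\circ f^k)$ is uniformly transverse to $E^+_p$. So its Jacobian on any subspace $O(b^\theta)$-close to $E^+_p$ is $(1+O(b^\theta))\mathcal J$. Differentiating \eqref{level} and using Lemma \ref{l.preball}, we find that $D\pi^+$ maps $T_z\mathcal G^+$ onto $E^+_p$ with Jacobian $1+O(b^{\theta/4})$. It vanishes on $T_z\mathcal G^-$. The symmetric statements hold for $\pi^-$, and $T_z\mathcal G^\pm$ is $O(b^\theta)$-close to $E^\pm_p$. Hence
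$$|\det D\Pi|=1+O(b^{\theta/4}).$$
Since $\Pi$ is injective with image in $(1+Cb^\theta)Q_p$, the push-forward of $\mu_p|_\Omega$ under $\Pi$ differs from $\mu_p$ in total variation by $O(\eps_p)$, where
$$\eps_p=\mu_p(M\setminus\Omega)+b^{\theta/4}.$$

By Lemma \ref{l.preball}, on $\Omega\cap Q_p$ we have $|\Phi-\Phi\circ\pi^+|\le b^{1/2}$ and $|\Psi-\Psi\circ\pi^-|\le b^{1/2}$. Therefore $\mu_p(\Phi\Psi)$, $\mu_p(\Phi)$ and $\mu_p(\Psi)$ are within $O(\eps_p)$ of
$$\int\Phi(z^+)\Psi(z^-)\,d\mu_p(z),\qquad\int\Phi(z^+)\,d\mu_p(z),\qquad\int\Psi(z^-)\,d\mu_p(z),$$
respectively. The components $z^-$ and $z^+$ are independent under $\mu_p$, so the first integral is the product of the other two. We conclude that
$$|\mu_p(\Phi\Psi)-\mu_p(\Phi)\mu_p(\Psi)|\le C\eps_p.$$
Integrating over $p$ and using \eqref{average} and \eqref{omega} proves Theorem \ref{t.boxes}.

\end{document}
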